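\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{crl}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{openquestion}[equation]{Open question}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\MK}{\mathcal{M}_{\mathrm{K3}}}
\newcommand{\Mad}{\overline{\mathcal{M}}_{\mathrm{K3}}^{\mathrm{ad}}}
\newcommand{\eps}{\varepsilon}

\title{Periods and limits of almost Ricci-flat metrics on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ouyang and Tian proved that the Gromov--Hausdorff limit of unit-diameter hyperk\"ahler K3 surfaces is determined by the limit of their periods in a Satake compactification. We prove the same statement for arbitrary Riemannian metrics on the K3 manifold whose Ricci curvature tends to zero in the normalized $L^p$ norm for some $p>2$. No lower bound on the volume is assumed. The statement is false for $p<2$. As corollaries, we classify the limits of almost Ricci-flat K3 surfaces and show that exotic K3 surfaces are not almost Ricci-flat.
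\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Ricci-flat metric on the K3 manifold is hyperk\"ahler, and its period determines it up to scale and isometry. The period also governs the way such metrics degenerate. In this paper we show that it continues to do so when the Einstein equation holds only approximately.

Write $\overline{\mathfrak M}$ for the Gromov--Hausdorff (GH) closure of the set of hyperk\"ahler K3 surfaces of diameter one. Let
\[
\MK=O(\Lambda_{\mathrm{K3}})\backslash \mathrm{Gr}_3^+(\Lambda_{\mathrm{K3}}\otimes\mathbb R)
\]
be the space of positive definite $3$-planes modulo isometries of the K3 lattice. The Torelli theorem gives a continuous map $\Phi:\MK\to\overline{\mathfrak M}$, which sends a plane to the hyperk\"ahler manifold or orbifold with that period (see \cite[\S2.1]{OT}). Let $\Mad$ be the Satake compactification of $\MK$ for the adjoint representation. The following was conjectured by Odaka--Oshima \cite{OO} and proved by Ouyang--Tian, building on Sun--Zhang \cite{SZ}.

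\begin{thm}[{\cite[Thm.~1.2]{OT}}]\label{thm-OT}
The map $\Phi$ extends to an explicit continuous map $\overline\Phi:\Mad\to\overline{\mathfrak M}$.
\end{thm}

Ouyang \cite{Ou} has since proved the analogue for Enriques surfaces, and Fu--Ouyang \cite{FO} have applied the period analysis of \cite{OT} to nef classes. These works concern exactly Ricci-flat metrics.

Less is known about almost Ricci-flat metrics. Assuming a lower volume bound, Kapovitch--Lott \cite{KL} showed that an almost Ricci-flat spin $4$-manifold with nonzero $\hat A$-genus admits a Ricci-flat metric. For collapse to dimension two, Lott \cite{Lo} showed under additional assumptions that the geometry is asymptotically semiflat away from the region where the curvature blows up.

\subsection{Statement of results}

Every Riemannian metric $g$ on the K3 manifold $X$ has a period. Its self-dual harmonic $2$-forms span a positive $3$-plane $H^+_g\subset H^2(X,\mathbb R)$, and we denote the resulting point by $\mathcal P(g)\in\MK$. It depends only on the conformal class of $g$. We use the normalized norms
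\[
\|f\|_p=\Big(\frac1{\vol(X,g)}\int_X|f|^p\,d\vol_g\Big)^{1/p},
\]
so that $\|\Ric_g\|_p\le\sup|\Ric_g|$. Our main result is proved in \S\ref{section-main-proof}.

\begin{thm}\label{thm-main}
For each $p>2$ there is a constant $C$ such that every Riemannian metric $g$ of diameter one on the K3 manifold $X$ satisfies
\[
d_{GH}\big((X,g),\ \Phi(\mathcal P(g))\big)\le C\,\|\Ric_g\|_p^{1/60}.
\]
Consequently, if $g_k$ are metrics of diameter one with $\|\Ric_{g_k}\|_p\to0$ and $\mathcal P(g_k)\to\eta_\infty\in\Mad$, then $(X,g_k)$ converges to $\overline\Phi(\eta_\infty)$.
\end{thm}

For Ricci-flat $g_k$ the last sentence is Theorem~\ref{thm-OT}, which we use in deducing it. The new content is the estimate, whose constant is uniform up to the whole Satake boundary. We have not tried to optimize the exponent $1/60$. The description of $\overline{\mathfrak M}$ in \cite[\S2]{OT} now gives a classification.

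\begin{crl}\label{crl-classification}
Let $p>2$. The GH limits of unit-diameter metrics $g_k$ on the K3 manifold with $\|\Ric_{g_k}\|_p\to0$ are exactly the following spaces of diameter one:
\begin{itemize}
\item hyperk\"ahler K3 surfaces, possibly with ADE singularities;
\item flat orbifolds $T^3/\{\pm1\}$;
\item generalized K\"ahler--Einstein metrics on the bases $\mathbb P^1$ of elliptic K3 surfaces;
\item the segment.
\end{itemize}
\end{crl}

The upper bound on the curvature need not be small.

\begin{crl}\label{crl-lower}
Let $g_k$ be unit-diameter metrics on the K3 manifold $X$ with $\Ric_{g_k}\ge-\eps_kg_k$, where $\eps_k\to0$. Suppose that $\|\scal_{g_k}\|_p$ is bounded for some $p>2$. If $\mathcal P(g_k)\to\eta_\infty\in\Mad$, then $(X,g_k)$ converges to $\overline\Phi(\eta_\infty)$.
\end{crl}

The range of $p$ in Theorem~\ref{thm-main} is optimal, except possibly for the endpoint.

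\begin{prop}\label{prop-sharp}
There are unit-diameter metrics $g_k$ on the K3 manifold such that $\|\Ric_{g_k}\|_p\to0$ for all $1\le p<2$, and whose GH limit does not belong to $\overline{\mathfrak M}$.
\end{prop}

Theorem~\ref{thm-main} follows from a stability theorem in which the smooth structure is not prescribed. Here $\chi$ is the Euler characteristic and $\operatorname{sign}$ is the signature.

\begin{thm}\label{thm-stability}
For each $p>2$ there are $\eps_0,C>0$ with the following property. Let $X$ be a closed connected oriented $4$-manifold with $b^+(X)\ge3$ and $2\chi(X)+3\operatorname{sign}(X)\le0$. Let $g$ be a metric of diameter one with $\|\Ric_g\|_p\le\eps$, where $0<\eps\le\eps_0$. Then $X$ carries hyperk\"ahler metrics $g'$, with $H^+_{g'}$ arbitrarily close to $H^+_g$, such that
\[
d_{GH}\big((X,g),(X,g')\big)\le C\eps^{1/60}.
\]
In particular, $X$ is diffeomorphic to the K3 manifold or to $T^4$.
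\end{thm}

Thus $\|\Ric_g\|_p>\eps_0$ for every unit-diameter metric on a manifold which is homeomorphic but not diffeomorphic to K3. For such manifolds this removes the volume assumption from \cite{KL}.

\subsection{About the proof}

The metric $g$ may be arbitrarily collapsed and may contain bubbles at many scales. We do not analyze these structures. Instead we deform $g$ to a hyperk\"ahler metric, using estimates in which neither the volume nor the anti-self-dual Weyl curvature appears.

First, the Hitchin--Thorpe identity shows that the self-dual Weyl curvature is small in $L^2$. We deduce that an $L^2$-orthonormal basis of self-dual harmonic forms is almost orthonormal at every point. It is therefore a hypersymplectic triple in the sense of Donaldson \cite{Don}.

Second, we evolve this triple by the hypersymplectic flow of Fine--Yao \cite{FY1}, which preserves the period. Long-time existence for almost orthonormal triples is due to them \cite{FY2}, and they proved convergence under further assumptions on the flow. A recent preprint \cite{OAI} shows that every hypersymplectic triple on a closed $4$-manifold can be deformed to a hyperk\"ahler one. We do not use it, because we need a deformation that is small uniformly under collapse. Our main step, Theorem~\ref{thm-flow}, gives exponential decay with constants depending only on a normalized Sobolev constant. A spectral gap, combined with a modification of Perelman's entropy, forces the torsion to decay. Conversely, the Ricci tensor is a divergence of the torsion up to quadratic terms, so this decay preserves the spectral gap.

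Third, we show that the initial and final heat operators are close, and that this forces the two metric spaces to be close.

Section~\ref{section-background} collects background. The three steps are carried out in \S\ref{section-harmonic}, \S\ref{section-flow} and \S\ref{section-limits}.

\section{Background}\label{section-background}

All manifolds are connected and oriented. The Laplacian $\Delta$ on functions is nonpositive, and $\bar f$ is the mean of $f$. Constants $C,c>0$ may change from line to line.

\subsection{Integral Ricci bounds}

Let $\mu$ be the volume measure normalized to have mass one, and let $H_t=e^{t\Delta}$. Let $\Ric_-\ge0$ be the negative part of the lowest eigenvalue of $\Ric$.

\begin{prop}\label{prop-integral}
For $p>2$ there are $\eps_0,C$ such that a closed $4$-manifold of diameter one with $\|\Ric_-\|_p\le\eps\le\eps_0$ satisfies:
\begin{enumerate}
\item[(i)] $\|f-\bar f\|_4\le C\|\nabla f\|_2$, and $\|f-\bar f\|_\infty\le C_q\|\nabla f\|_q$ for $q>4$;
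\item[(ii)] $\|H_tf\|_\infty\le Ct^{-2/r}\|f\|_r$ and $\mu(B(x,t))\ge t^4/C$, for $0<t\le1$ and $r\ge1$;
\item[(iii)] $|\nabla H_tf|^2\le(1+C\eps)H_t|\nabla f|^2$ for $0<t\le1$.
\end{enumerate}
\end{prop}

\begin{proof}
The isoperimetric inequality under integral Ricci bounds \cite{Gal,PS,DWZ} states that $\|f-\bar f\|_{4/3}\le C\|\nabla f\|_1$ if $\eps_0$ is small. Parts (i) and (ii) are standard consequences \cite{SC}.

By (ii) and $p>2$, we have $\kappa:=\int_0^1\|H_t\Ric_-\|_\infty\,dt\le C\eps$. By the Bochner formula, $|\nabla H_tf|$ is a subsolution of $\partial_t-\Delta-\Ric_-$. Let $x_s$ be the diffusion generated by $\Delta$. The Feynman--Kac formula and Cauchy--Schwarz give
\[
|\nabla H_tf|^2\le \mathbb E\Big[\exp\Big(2\int_0^t\Ric_-(x_s)\,ds\Big)\Big]\,H_t|\nabla f|^2 .
\]
By Khas'minskii's lemma, the expectation is at most $(1-2\kappa)^{-1}$.
\end{proof}

\subsection{Hypersymplectic triples}

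A \emph{hypersymplectic triple} is a triple $\omega=(\omega_1,\omega_2,\omega_3)$ of closed $2$-forms such that the matrix $(\omega_a\wedge\omega_b)$ is everywhere positive definite. There is a unique metric $g_\omega$ for which the $\omega_a$ are self-dual and
\[
\omega_a\wedge\omega_b=2Q_{ab}\,d\vol_{g_\omega},\qquad\det Q=1.
\]
If $Q=I$, the triple is hyperk\"ahler. We only consider triples with $|Q-I|\le\frac12$. Put $\sigma=Q^{-1/2}\omega$. This is an orthogonal frame of $\Lambda^+$ of constant length.

\begin{lem}\label{lem-divergence}
We have $|\nabla\sigma|\le C|dQ|$. There is a $3$-tensor $Z$ with $|Z|\le C|dQ|$ such that $\Ric_{ij}=\nabla^kZ_{kij}+O(|dQ|^2)$.
\end{lem}

\begin{proof}
Let $A$ be the connection form of $\Lambda^+$ in the frame $\sigma$. Then $A\wedge\sigma=d\sigma=d(Q^{-1/2})\wedge\omega$. The map $A\mapsto A\wedge\sigma$ is an isomorphism $\Lambda^1\otimes\mathfrak{so}(3)\to\Lambda^3\otimes\mathbb R^3$. Hence $|A|\le C|dQ|$. The Ricci tensor is a contraction of the curvature $dA+A\wedge A$ of $\Lambda^+$ with $\sigma$ and the metric. Moving the derivative outside this contraction produces an error $O(|A|^2)$.
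\end{proof}

The \emph{hypersymplectic flow} is
\[
\partial_t\omega=d\big(Q\,d^*(Q^{-1}\omega)\big).
\]
It preserves the classes $[\omega_a]$. It is the Laplacian flow of a closed $G_2$-structure on $X\times T^3$ with metric $g_\omega+Q_{ab}\,dy^ady^b$, whose torsion $T$ is linear in $dQ$. We write $dQ*dQ$ for a universal quadratic expression in $dQ$ whose coefficients are built from $\sigma$, the metric, and smooth functions of $Q$. We use the following results, with the evolution equations recorded in this abbreviated form.

\begin{thm}[Fine--Yao \cite{FY1}]\label{thm-FY}
On a closed $4$-manifold the flow has a unique short-time solution. It extends past any finite time up to which $|T|$ is bounded. The metrics $g_t=g_{\omega(t)}$ satisfy
\[
\partial_tQ=\Delta Q+dQ*dQ,\qquad \partial_tg=-2\Ric+E,\qquad\partial_t\,d\vol=\theta\,d\vol,
\]
where $E=dQ*dQ$ and $0\le\theta\le C|dQ|^2$.
\end{thm}

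Taking the trace of the second equation gives $|\scal|\le C|dQ|^2$.

\section{Self-dual harmonic forms}\label{section-harmonic}

This section proves the following proposition. Constants depend only on $p$.

\begin{prop}\label{prop-harmonic}
There is $q=q(p)>4$ such that the following holds for $(X,g)$ as in Theorem~\ref{thm-stability}, if $\eps_0$ is small. We have $b^+(X)=3$. If $\omega_1,\omega_2,\omega_3$ are self-dual harmonic forms such that $G_{ab}=\frac12\langle\omega_a,\omega_b\rangle$ has mean $\delta_{ab}$, then
\[
\|G-I\|_\infty+\|dG\|_q\le C\sqrt\eps .
\]
\end{prop}

Let $F$ be the curvature of $\Lambda^+$. Its self-dual part consists of $W^+$ and $\scal$, and its anti-self-dual part $F^-$ is the trace-free Ricci tensor $\Ric_0$. The identity \cite[Ch.~6]{Be}
\[
2\chi+3\operatorname{sign}=\frac1{4\pi^2}\int_X\Big(2|W^+|^2+\frac{\scal^2}{24}-\frac{|\Ric_0|^2}2\Big)d\vol
\]
and the topological hypothesis give
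\begin{equation}\label{eq-F}
\|F\|_2\le C\eps,\qquad |F^-|\le C|\Ric|.
\end{equation}
An $L^2$ bound for $W^+$ is critical, so the usual Weitzenb\"ock equation does not give pointwise control. We use a first-order system whose source involves only $F^-$.

Let $\mathcal K\subset\Lambda^1\otimes\Lambda^+$ be the kernel of the wedge product. It is a parallel subbundle. For a $\Lambda^+$-valued $1$-form $B$, write $dB=d^+B+d^-B$ for the self-dual and anti-self-dual parts of its covariant exterior derivative.

\begin{lem}\label{lem-coercive}
Every section $B$ of $\mathcal K$ satisfies $\|\nabla B\|_2\le C\|d^-B\|_2+C\sqrt\eps\,\|B\|_4$.
\end{lem}

\begin{proof}
The Weitzenb\"ock formula for $\Lambda^+$-valued $1$-forms involves only $\Ric$ and $F$. By \eqref{eq-F},
\[
\|\nabla B\|_2^2\le\|d^+B\|_2^2+\|d^-B\|_2^2+\|d^*B\|_2^2+C\eps\|B\|_4^2 .
\]
Apply Stokes' theorem to $\langle dB\wedge dB\rangle$ and use $ddB=F\wedge B$. This gives
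\[
\|d^+B\|_2^2\le\|d^-B\|_2^2+C\eps\|B\|_4^2 .
\]
It remains to show that $|d^*B|\le C|d^+B|$ pointwise.

Choose an orthogonal frame $\sigma_a$ of $\Lambda^+$, with $|\sigma_a|^2=2$, which is parallel at the given point. Write $B=\sum B_a\otimes\sigma_a$. The operators $I_a\xi=*(\xi\wedge\sigma_a)$ on $1$-forms satisfy the quaternion relations up to sign, and $B\in\mathcal K$ means $\sum I_aB_a=0$. Applying $I_1$ gives $B_1=\pm(I_3B_2-I_2B_3)$. At the given point, $d^*(I_a\xi)=\pm\langle d\xi,\sigma_a\rangle$. So $d^*B_1$ is a combination of components of $d^+B$, and the same holds for $d^*B_2$ and $d^*B_3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-harmonic}]
Let $\alpha$ be a self-dual harmonic form with $\|\alpha\|_2^2=2$, and put $B=\nabla\alpha$. The Weitzenb\"ock formula on $\Lambda^+$ involves only $W^+$ and $\scal$. With Proposition~\ref{prop-integral}(i) it gives
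\[
\|B\|_2^2\le C\eps\|\alpha\|_4^2\le C\eps(1+\|B\|_2^2).
\]
Hence $\|B\|_2\le C\sqrt\eps$. Since $\alpha$ is closed, $B$ is a section of $\mathcal K$. Since $dB=F\cdot\alpha$, we have $|d^-B|\le C|\Ric||\alpha|$.

For small $\beta,\eta>0$, put $\phi=(|B|^2+\eta)^{\beta/2}$. Then $|\nabla\phi||B|\le\beta\phi|\nabla B|$, so
\[
|\nabla(\phi B)|\ge(1-\beta)\phi|\nabla B|,\qquad
|d^-(\phi B)|\le C\phi|\Ric||\alpha|+C\beta\phi|\nabla B|.
\]
Apply Lemma~\ref{lem-coercive} to $\phi B$. If $\beta$ is small, the term containing $\beta$ is absorbed. Proposition~\ref{prop-integral}(i) gives $\|\phi B\|_4\le C\|\nabla(\phi B)\|_2+\|\phi B\|_1$. For small $\eps$ we obtain
\[
\|\phi B\|_4\le C\|\alpha\|_\infty\|\phi\Ric\|_2+C\|\phi B\|_1 .
\]
Put $q=4(1+\beta)$, and fix $\beta$ so small that also $\beta/q+1/p\le1/2$. Letting $\eta\to0$ and using H\"older's inequality,
\[
\|B\|_q^{1+\beta}\le C\big(\eps\|\alpha\|_\infty+\|B\|_2\big)\|B\|_q^\beta .
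\]
By Proposition~\ref{prop-integral}(i), $\|\alpha\|_\infty\le C(1+\|B\|_q)$. Therefore $\|\alpha\|_\infty\le C$ and $\|\nabla\alpha\|_q\le C\sqrt\eps$.

It follows that the pointwise inner product of two such forms has gradient $O(\sqrt\eps)$ in $L^q$. So it differs from its mean by $O(\sqrt\eps)$ everywhere. This proves the estimate for $G$. If $b^+\ge4$, four $L^2$-orthogonal forms would be pointwise independent, which is impossible because $\Lambda^+$ has rank three.
\end{proof}

\section{Uniform convergence of the hypersymplectic flow}\label{section-flow}

Let $\omega$ be a hypersymplectic triple on a closed manifold $X$ with $b^+(X)=3$, normalized by $\int_X\omega_a\wedge\omega_b=2v\,\delta_{ab}$ for some $v>0$. Along the flow put $\mu_t=v^{-1}d\vol_{g_t}$. In this section, integrals and norms at time $t$ refer to $g_t$ and $\mu_t$. Since the classes are fixed,
\begin{equation}\label{eq-mean}
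\int Q\,d\mu_t=I\quad\text{for all }t.
\end{equation}
The essential feature of the next theorem is that its constants do not depend on $v$.

\begin{thm}\label{thm-flow}
Given $S\ge1$ and $q>4$, there are $\delta_0,C,c>0$ with the following property. Suppose that at $t=0$
\[
\|f-\bar f\|_4\le S\|\nabla f\|_2\ \text{ for all }f,\qquad\|Q-I\|_\infty+\|dQ\|_q\le\delta\le\delta_0 .
\]
Then the flow exists for all $t\ge0$, and:
\begin{enumerate}
\item[(i)] $\|Q-I\|_\infty\le C\delta e^{-ct}$ and $\|dQ\|_\infty\le C\delta\,t^{-2/q}e^{-ct}$;
\item[(ii)] $\mu_0\le\mu_t\le(1+C\delta^2)\mu_0$, and $\mu_t(B_{g_t}(x,r))\ge cr^4$ for $r\le1$;
\item[(iii)] for $0<\tau\le1$, in the operator norm of $L^2(\mu_0)$,
\[
\|(1-\tau\Delta_{g_t})^{-1}-(1-\tau\Delta_{g_0})^{-1}\|\le C\delta\tau^{-1/2};
\]
\item[(iv)] if no integral class of square $-2$ is orthogonal to all $[\omega_a]$, then $\omega(t)$ converges smoothly to a hyperk\"ahler triple.
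\end{enumerate}
\end{thm}

\subsection{Long-time existence}

This part is known \cite{FY2}. We include the argument because we need the inequalities \eqref{eq-sub}. Put $\Box=\partial_t-\Delta$ and $z=|Q-I|^2$, using the Euclidean norm on matrices. In the Bochner formula for $|dQ|^2$, the Ricci term cancels against the term $-2\Ric$ in $\partial_tg$. Theorem~\ref{thm-FY} and the bound $|\nabla\sigma|\le C|dQ|$ therefore give
\[
\Box|dQ|^2\le-|\nabla dQ|^2+C_0|dQ|^4,\qquad\Box z\le(-2+C\sqrt z)|dQ|^2 .
\]
Set $K=2C_0+2$ and $w=(1+Kz)|dQ|^2$. The cross term in $\Box w$ is at most
\[
8K\sqrt z\,|dQ|^2|\nabla dQ|\le|\nabla dQ|^2+16K^2z|dQ|^4 .
\]
So, as long as $z$ is below a universal constant,
\begin{equation}\label{eq-sub}
\Box z\le-|dQ|^2,\qquad\Box w\le-|dQ|^4,\qquad|dQ|^2\le w\le2|dQ|^2 .
\end{equation}
By the maximum principle, $z\le\delta^2$ is preserved and $\sup w$ is nonincreasing. Thus the torsion is bounded and the flow exists for all time. By \eqref{eq-mean} and $\operatorname{tr}Q\ge3$, we have $\frac12\le\mu_t(X)\le1$.

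The function $(t-s)w+2z$ is a subsolution of $\Box$ for $s\le t\le s+1$. Hence
\begin{equation}\label{eq-bernstein}
\sup w(s+1)\le2\sup z(s)\le2\delta^2 .
\end{equation}

\subsection{A monotone entropy}

Let $C_1$ be a large universal constant, and define $U$ by $4U=C_1w-\scal$. Then $\theta\le U\le Cw$. Set
\[
\nu(t,\tau)=\inf_{\|\phi\|_2=1}\int\Big(4\tau\big(|\nabla\phi|^2-U\phi^2\big)-\phi^2\log\phi^2\Big)d\mu_t-2\log\tau .
\]
Up to an additive constant, this functional is Perelman's $\mathcal W$ \cite{Pe} minus $C_1\tau\int w\phi^2$. Perelman's entropy was applied to flows of $G_2$-structures by G.~Chen \cite{Ch}, with an error controlled by the supremum of the torsion. The extra term removes that error.

\begin{lem}\label{lem-entropy}
For $s\le t$ we have $\nu(t,\tau)\ge\nu(s,\tau+t-s)$. Moreover, for a constant $C_2=C_2(S)$ and all $\tau>0$,
\[
\nu(0,\tau)\ge-C_2-2\log(1+\tau)-C_2\delta^2\tau .
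\]
\end{lem}

\begin{proof}
Let $\dot\tau=-1$, and let $u=\phi^2=(4\pi\tau)^{-2}e^{-f}$ be a positive solution of $\partial_t(u\,d\mu_t)=-\Delta u\,d\mu_t$ of mass one. Put $P=\Ric+\nabla^2f-g/(2\tau)$. Perelman's first variation formula, applied to $\partial_tg=-2\Ric+E$, gives
\[
\frac{d\mathcal W}{dt}=\tau\int\big(2|P|^2-\langle E,P\rangle\big)u\ge-\frac\tau8\int|E|^2u\ge-C\tau\int|dQ|^4u .
\]
By \eqref{eq-sub},
\[
\frac d{dt}\Big(\tau\int wu\Big)=-\int wu+\tau\int(\Box w)u\le-\tau\int|dQ|^4u .
\]
So $\mathcal W-C_1\tau\int wu$ is nondecreasing if $C_1$ is large. Solving for $u$ backwards from arbitrary data at time $t$ proves the first claim.

At $t=0$, let $\|\phi\|_2=1$ and $y=\|\nabla\phi\|_2^2$. Then $\|\phi\|_4^2\le C(1+y)$ and $\|U\|_2\le C\delta^2$. The inequalities of H\"older and Jensen give
\[
\int U\phi^2\le C\delta^2(1+y),\qquad\int\phi^2\log\phi^2\le\log\int\phi^4\le C+2\log(1+y).
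\]
For small $\delta$, the functional is thus at least $2\tau y-2\log(\tau(1+y))-C-C\delta^2\tau$. Now use $\tau(1+y)\le(1+\tau)e^{\tau y}$.
\end{proof}

\subsection{Decay in the presence of a spectral gap}

Let $\lambda(t)$ be the first nonzero eigenvalue of $-\Delta_{g_t}$. Put $\lambda_*=1/(2S^2)$, so that $\lambda(0)\ge2\lambda_*$. In this subsection and the next, we work on an interval $[0,t_1]$ on which $\lambda\ge\lambda_*$. No constant will depend on $t_1$.

\begin{lem}\label{lem-logsob}
There is $N=N(S)$ such that $\nu(t,\tau)\ge-N$ for $t\le t_1$ and $0<\tau\le1$, provided $\delta_0$ is small.
\end{lem}

\begin{proof}
Put $L=1+(N+2)/(4\lambda_*)$. Since $L$ is linear in $N$, we can choose $N$ with $N\ge C_2+2+2\log(L+3)$. For $t\le L+1$ and small $\delta_0$, the claim follows from Lemma~\ref{lem-entropy}. It therefore suffices to show that the claim at a time $s\in[1,t_1]$ implies the claim at time $s+L$.

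Let $\|\phi\|_2=1$ at time $s$, and put $\psi=\phi-\bar\phi$. We apply Rothaus' inequality \cite[\S5.1]{BGL}, adding $1$ to account for $\mu_s(X)\in[\frac12,1]$. We then use $\nu(s,1)\ge-N$, $U\ge0$, and the spectral gap:
\begin{align*}
\int\phi^2\log\phi^2&\le\int\psi^2\log\frac{\psi^2}{\|\psi\|_2^2}+2\|\psi\|_2^2+1\\
&\le4\|\nabla\phi\|_2^2+(N+2)\|\psi\|_2^2+1\le4L\|\nabla\phi\|_2^2+1 .
\end{align*}
By \eqref{eq-bernstein}, $U(s)\le C\delta^2$. For $\tau\le1$ and small $\delta_0$ we conclude that
\[
\nu(s+L,\tau)\ge\nu(s,L+\tau)\ge-1-C\delta^2(L+1)-2\log(L+1)\ge-N .\qedhere
\]
\end{proof}

Since $U\ge0$, Lemma~\ref{lem-logsob} contains the inequalities
\[
\int\phi^2\log\phi^2\le4\tau\|\nabla\phi\|_2^2-2\log\tau+N\qquad(\|\phi\|_2=1,\ 0<\tau\le1).
\]
These imply $\|\phi\|_4\le C(\|\nabla\phi\|_2+\|\phi\|_2)$, and hence the bound $\mu_t(B(x,r))\ge cr^4$ in (ii); see \cite{Da,SC}.

\begin{lem}\label{lem-ultra}
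Let $0\le s<s'\le\min(s+1,t_1)$ and $r_0\ge2$. If $u\ge0$ and $\Box u\le0$, then $\|u(s')\|_\infty\le C(s'-s)^{-2/r_0}\|u(s)\|_{r_0}$.
\end{lem}

\begin{proof}
We follow Davies \cite{Da}, and may assume $u>0$. Put $r(t)=r_0(s'-s)/(s'-t)$, $\tau=(s'-t)/2$, and $\phi=u^{r/2}/\|u^{r/2}\|_2$. Then
\[
\frac d{dt}\log\|u\|_{r}\le\frac{\dot r}{r^2}\int\phi^2\log\phi^2-\frac{4(r-1)}{r^2}\int|\nabla\phi|^2+\frac1r\int\theta\phi^2 .
\]
We have $4(r-1)/r^2\ge2/r=4\tau\dot r/r^2$ and $\theta\le U$. By Lemma~\ref{lem-logsob}, the right side is at most
\[
\frac{\dot r}{r^2}(N-2\log\tau)=\frac{N-2\log\tau}{r_0(s'-s)} .
\]
Integrate from $s$ to $s'$.
\end{proof}

We now prove (i) on $[0,t_1]$. Let $Q^\circ$ be the trace-free part of $Q$. It has mean zero by \eqref{eq-mean}. Since $\det Q=1$, we have $\operatorname{tr}Q-3=O(z)$, and so $z\le2|Q^\circ|^2$ for small $\delta$. Hence
\[
\frac d{dt}\int z\le\int\big(-|dQ|^2+\theta z\big)\le-\frac12\int|dQ|^2\le-\frac{\lambda_*}4\int z .
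\]
As $z\le\delta^2$, this gives $\|z(t)\|_2\le\delta^2e^{-\lambda_*t/8}$. Lemma~\ref{lem-ultra} then gives $\sup z(t)\le C\delta^2e^{-\lambda_*t/8}$. By \eqref{eq-bernstein}, the same bound holds for $\sup w(t)$ when $t\ge1$. For $t\le1$, Lemma~\ref{lem-ultra} with $u=w$ and $r_0=q/2$ gives $\sup w(t)\le C\delta^2t^{-4/q}$. This proves (i).

Put $a(t)=\|dQ\|_\infty$. Since $q>4$,
\begin{equation}\label{eq-a}
\int_0^{t_1}a\,dt\le C\delta,\qquad\int_0^{t_1}a^2\,dt\le C\delta^2 .
\end{equation}
Together with $0\le\theta\le Ca^2$, this completes the proof of (ii) on $[0,t_1]$.

\subsection{Persistence of the spectral gap}

By Lemma~\ref{lem-divergence} and integration by parts, all smooth functions $u,\phi$ satisfy
\begin{equation}\label{eq-ric}
\begin{split}
\Big|\int\Ric(\nabla u,\nabla\phi)\Big|\le{}&Ca\big(\|\nabla^2u\|_2\|\nabla\phi\|_2+\|\nabla u\|_2\|\nabla^2\phi\|_2\big)\\
&+Ca^2\|\nabla u\|_2\|\nabla\phi\|_2 .
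\end{split}
\end{equation}
The same bound holds with $\partial_tg$ in place of $\Ric$. Inserting \eqref{eq-ric} in the integrated Bochner formula gives
\begin{equation}\label{eq-hess}
\|\nabla^2u\|_2\le C\big(\|\Delta u\|_2+a\|\nabla u\|_2\big).
\end{equation}

Let $R_t=(1-\tau\Delta_{g_t})^{-1}$. Fix smooth functions $f,\psi$, and put $u=R_tf$ and $\phi=R_t\psi$. Differentiate the weak form of $u-\tau\Delta u=f$ in $t$, and then use $\phi$ as the test function. The result is
\[
\int\dot u\,\psi=\tau\int(\partial_tg)(\nabla u,\nabla\phi)+\int\theta\big((f-u)\phi-\tau\langle\nabla u,\nabla\phi\rangle\big).
\]
By the spectral theorem, each of $\|u\|_2$, $\tau^{1/2}\|\nabla u\|_2$ and $\tau\|\Delta u\|_2$ is at most $\|f\|_2$, and likewise for $\phi$ and $\psi$. So \eqref{eq-ric} and \eqref{eq-hess} give
\[
\|\partial_tR_t\|\le C(a\tau^{-1/2}+a^2).
\]
The norms of the spaces $L^2(\mu_t)$ are uniformly equivalent by (ii). Integrating with \eqref{eq-a} proves (iii) on $[0,t_1]$.

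Take $\tau=1$, and let $\rho=d\mu_t/d\mu_0=1+O(\delta^2)$. The operator $\rho^{1/2}R_t\rho^{-1/2}$ is self-adjoint on $L^2(\mu_0)$ and lies within $C\delta$ of $R_0$. Its second largest eigenvalue is $(1+\lambda(t))^{-1}$. By the min-max principle, $\lambda\ge\frac32\lambda_*$ on $[0,t_1]$ if $\delta_0$ is small. Since $\lambda$ is continuous, it never reaches $\lambda_*$. Thus $t_1$ is arbitrary, and (i)--(iii) hold for all time.

\subsection{Convergence}

We prove (iv) by the blow-up argument that \cite{FY1} uses at finite times. Constants in this subsection may depend on the given flow.

Let $\Lambda=(|\mathrm{Rm}|^2+|\nabla T|^2)^{1/2}$, computed for the $G_2$-structure on $X\times T^3$. We use the Shi-type estimates of Lotay--Wei \cite{LW}: if $\Lambda\le M$ on $[t-M^{-1},t]$, then $|\nabla^j\mathrm{Rm}|+|\nabla^{j+1}T|\le C_jM^{1+j/2}$ at time $t$. Up to terms quadratic in $dQ$, the curvature of $X\times T^3$ consists of the curvature of $g_t$ and of $\nabla dQ$. So, given (i), these estimates control all derivatives of $Q$, of $\omega$, and of the curvature of $g_t$.

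Suppose $\Lambda$ is unbounded. Choose $(x_k,t_k)$ with $M_k=\Lambda(x_k,t_k)=\sup_{t\le t_k}\Lambda\to\infty$. Then $t_k\to\infty$. By (ii), balls of radius $r\le M_k^{1/2}$ for the metric $M_kg_{t_k}$ have volume at least $cvr^4$. Hence a subsequence of $(X,M_k\omega(t_k),x_k)$ converges smoothly to a complete limit with Euclidean volume growth. By (i) the limit has $Q=I$, so it is hyperk\"ahler. It is not flat, since $\Lambda=1$ at its base point.

By Cheeger--Naber \cite{CN} and Bando--Kasue--Nakajima \cite{BKN}, the limit is ALE. By Kronheimer \cite{Kr}, it is diffeomorphic to the minimal resolution of $\mathbb C^2/\Gamma$ for a nontrivial finite group $\Gamma\subset SU(2)$. So it contains a sphere of self-intersection $-2$. Transplanting this sphere gives classes $\Sigma_k\in H_2(X,\mathbb Z)$ with
\[
\Sigma_k^2=-2,\qquad\int_{\Sigma_k}\omega_a=O(M_k^{-1}).
\]
The orthogonal complement of the classes $[\omega_a]$ is negative definite, so only finitely many classes of square $-2$ have bounded periods. Some $\Sigma_k$ is therefore orthogonal to all $[\omega_a]$, contrary to the assumption.

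Thus $\Lambda$ is bounded, and by (ii) the metrics $g_t$ have uniformly bounded geometry. Interpolating between (i) and the derivative bounds shows that all derivatives of $Q$ decay exponentially. Hence so do $\partial_t\omega$ and all its derivatives. The flow converges smoothly, and the limit has $Q=I$. This completes the proof of Theorem~\ref{thm-flow}.

\section{Limits of almost Ricci-flat metrics}\label{section-limits}

\subsection{From heat operators to distances}

\begin{lem}\label{lem-GH}
Let $g,g'$ be metrics of diameter at most $C$ on a closed $4$-manifold $X$, with normalized measures satisfying $\frac12\mu\le\mu'\le2\mu$. Suppose that both satisfy (ii) and (iii) of Proposition~\ref{prop-integral}, with $\delta$ in place of $\eps$. Suppose also that their heat operators satisfy
\[
\|H_\tau-H'_\tau\|_{L^2\to L^2}\le C\delta\tau^{-1/2}\qquad(0<\tau\le1).
\]
Then $d_{GH}((X,g),(X,g'))\le C'\delta^{1/30}$, where $C'$ depends only on the constants in the hypotheses.
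\end{lem}

\begin{proof}
We may assume that $\delta$ is small. Put
\[
V(f)=H_\tau(f^2)-(H_\tau f)^2=2\int_0^\tau H_s\big(|\nabla H_{\tau-s}f|^2\big)\,ds .
\]
Property (iii) gives the local Poincar\'e inequalities (cf.\ \cite[\S4.7]{BGL})
\[
(1+C\delta)^{-1}|\nabla H_\tau f|^2\le\frac{V(f)}{2\tau}\le(1+C\delta)\sup|\nabla f|^2 .
\]
The same holds for the quantity $V'$ defined by $g'$.

Let $f$ be $1$-Lipschitz for $g$, with $|f|\le C$. Then $\|V'(f)-V(f)\|_2\le C\delta\tau^{-1/2}$. For $h=H'_\tau H'_\tau f$, properties (ii) and (iii) give
\[
|\nabla h|_{g'}^2\le\frac{1+C\delta}{2\tau}H'_\tau V'(f)\le1+C\delta\tau^{-5/2}.
\]
Also $\|h-f\|_2\le\|H_{2\tau}f-f\|_2+C\delta\tau^{-1/2}\le C(\tau^{1/2}+\delta\tau^{-1/2})$. Take $\tau=\delta^{1/3}$ and divide $h$ by $1+C\delta^{1/6}$. We find that $f$ is within $C\delta^{1/6}$ in $L^2$ of a function which is $1$-Lipschitz for $g'$. The same is true with $g$ and $g'$ exchanged.

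Let $\{x_i\}$ be a maximal $r$-separated set for $g$. It has at most $Cr^{-4}$ points. Approximate each $f_i=d_g(x_i,\cdot)$ in this way by a function $h_i$. By Chebyshev's inequality, $|f_i-h_i|\le r$ for all $i$ outside a set of measure at most $C\delta^{1/3}r^{-6}$. For $x,y$ outside this set, choose $x_i$ within distance $r$ of $x$. Then
\[
d_g(x,y)\le f_i(y)-f_i(x)+2r\le d_{g'}(x,y)+4r .
\]
By symmetry, $|d_g-d_{g'}|\le4r$ on $Y\times Y$, for a set $Y$ whose complement has measure at most $C\delta^{1/3}r^{-6}$. Let $r$ be a large multiple of $\delta^{1/30}$. Then this measure is smaller than that of any $r$-ball of either metric. So $Y$ is $r$-dense for both metrics, and the lemma follows.
\end{proof}

\subsection{Proof of the main theorems}\label{section-main-proof}

\begin{proof}[Proof of Theorem~\ref{thm-stability}]
Take the triple $\omega$ of Proposition~\ref{prop-harmonic}. It is hypersymplectic, with
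\[
v=\vol(X,g),\qquad g_\omega=(\det G)^{1/6}g,\qquad Q=(\det G)^{-1/3}G .
\]
So, for $\delta$ a suitable multiple of $\sqrt\eps$,
\begin{equation}\label{eq-initial}
(1-\delta)g<g_\omega<(1+\delta)g,\qquad\|Q-I\|_\infty+\|dQ\|_q<\delta .
\end{equation}
The positive $3$-planes orthogonal to some integral class of square $-2$ form a countable union of proper submanifolds of the Grassmannian. We avoid them by adding arbitrarily small harmonic forms to the $\omega_a$ and normalizing again. This preserves \eqref{eq-initial}.

By Proposition~\ref{prop-integral}(i) and \eqref{eq-initial}, Theorem~\ref{thm-flow} applies with $S=S(p)$. The flow converges to a hyperk\"ahler metric $g'$, and $H^+_{g'}$ is the span of the $[\omega_a]$. By Theorem~\ref{thm-flow}(ii), $g'$ has diameter at most $C$, and $d\mu'/d\mu=1+O(\delta)$. Being Ricci-flat, $g'$ satisfies (ii) and (iii) of Proposition~\ref{prop-integral}.

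The Dirichlet forms and measures of $g$ and $g_\omega$ agree up to factors $1+O(\delta)$. Subtracting the weak resolvent equations shows that their resolvents $(1-\tau\Delta)^{-1}$ differ by $O(\delta)$ in operator norm. With Theorem~\ref{thm-flow}(iii), this gives
\[
\|(1-\tau\Delta_g)^{-1}-(1-\tau\Delta_{g'})^{-1}\|\le C\delta\tau^{-1/2}\qquad(0<\tau\le1).
\]
Conjugate the second operator by $(d\mu'/d\mu)^{1/2}$. This changes it by $O(\delta)$ and makes both operators self-adjoint on $L^2(\mu)$.

We have $e^{\tau\Delta}=\Psi((1-\tau\Delta)^{-1})$, where $\Psi\in C_c^\infty(\mathbb R)$ equals $e^{1-1/x}$ on $(0,1]$. Bounded self-adjoint operators satisfy $\|e^{isA}-e^{isA'}\|\le|s|\,\|A-A'\|$, so Fourier inversion gives $\|\Psi(A)-\Psi(A')\|\le C\|A-A'\|$. Hence $\|H_\tau-H_\tau'\|\le C\delta\tau^{-1/2}$. Lemma~\ref{lem-GH} now bounds the GH distance by $C\delta^{1/30}\le C\eps^{1/60}$. Finally, a closed hyperk\"ahler $4$-manifold is a K3 surface or a torus.
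\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main} and Corollary~\ref{crl-classification}]
The K3 manifold has $b^+=3$ and $2\chi+3\operatorname{sign}=0$. The estimate is trivial if $\|\Ric_g\|_p\ge\eps_0$. Otherwise, apply Theorem~\ref{thm-stability} with any $\eps$ such that $\|\Ric_g\|_p<\eps\le\eps_0$. The diameter of $g'$ is $1+O(\eps^{1/60})$, and its unit-diameter rescaling is $\Phi(\mathcal P(g'))$. So $(X,g)$ is within $C\eps^{1/60}$ of $\Phi(\mathcal P(g'))$. Let $H^+_{g'}\to H^+_g$, using the continuity of $\Phi$, and then let $\eps\to\|\Ric_g\|_p$. This proves the estimate.

The convergence statement now follows from Theorem~\ref{thm-OT}. The estimate also shows that all limits in Corollary~\ref{crl-classification} lie in $\overline{\mathfrak M}$. Every point of $\overline{\mathfrak M}$ is by definition a limit of Ricci-flat metrics.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{crl-lower}]
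Since $\hat A(X)=2$, there is a harmonic spinor $\psi$ for $g_k$ with $\|\psi\|_2=1$. The Lichnerowicz formula reads
\[
\|\nabla\psi\|_2^2+\frac14\int\scal\,|\psi|^2\,d\mu=0 .
\]
Hence $\|\nabla\psi\|_2^2\le\eps_k$ and $\int\scal|\psi|^2d\mu\le0$. Proposition~\ref{prop-integral}(i), applied to $|\psi|$, gives $\|1-|\psi|^2\|_2\le C\sqrt{\eps_k}$. Therefore
\[
\int\scal\,d\mu\le\int\scal\,(1-|\psi|^2)\,d\mu\le C\sqrt{\eps_k}\,\|\scal\|_2\longrightarrow0 .
\]
The lower bound on $\Ric$ implies $|\Ric|\le\scal+C\eps_k$. So $\|\Ric_{g_k}\|_1\to0$, while $\|\Ric_{g_k}\|_p$ is bounded. By interpolation, $\|\Ric_{g_k}\|_{p'}\to0$ for $2<p'<p$, and Theorem~\ref{thm-main} applies.
\end{proof}

\subsection{Failure below the critical exponent}

\begin{proof}[Proof of Proposition~\ref{prop-sharp}]
The unit ball of $\mathbb R^4$ contains an embedded $T^2\times D^2$, and hence a separating collar $T^3\times[0,1]$. Fix a metric on the ball which is Euclidean near the boundary and is a flat product on the collar. Let $h_L$ be obtained by lengthening the collar to length $L$. The integral of $|\Ric_{h_L}|^p$ does not depend on $L$.

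Fix a hyperk\"ahler metric $g$ on the K3 manifold $X$ and a point $x$. Using a cutoff in normal coordinates on $B(x,2r)$, modify $g$ so that it is Euclidean on the coordinate ball of radius $r$. The curvature remains bounded as $r\to0$. Replace this ball by the ball with metric $r^2h_{1/r}$, and call the resulting metric $g_r$. Then
\[
\int_X|\Ric_{g_r}|^p\,d\vol\le Cr^{4-2p}+Cr^4,\qquad\vol(X,g_r)\to\vol(X,g).
\]
So $\|\Ric_{g_r}\|_p\to0$ for $p<2$. The collar has length one, while its cross-sections and the two pieces at its ends have diameter $O(r)$. Thus $(X,g_r)$ converges to $(X,g)$ with a unit segment attached at $x$. Rescaling to diameter one changes the metrics by bounded factors. The limit has Hausdorff dimension four and is not an orbifold, so it does not belong to $\overline{\mathfrak M}$.
\end{proof}

\subsection{Further discussion and questions}

Two natural strengthenings of Theorem~\ref{thm-main} are not proved here.

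\begin{itemize}
\item We do not know whether the convergence statement holds for $p=2$. We use $p>2$ both for Proposition~\ref{prop-integral} and for the pointwise estimate in Proposition~\ref{prop-harmonic}.

\item Under a lower Ricci bound alone, we cannot show that the harmonic triple is nondegenerate everywhere, so the flow cannot be started.
\end{itemize}

\begin{openquestion}
Does Corollary~\ref{crl-lower} hold without the bound on $\|\scal_{g_k}\|_p$?
\end{openquestion}

\end{document}
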